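# Defining equations for cyclotomic associators and for the motivic Galois group of Z[μ_{2^n}, 1/2]

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calaque and Gonzalez identified the isomorphisms between the moperads of cyclotomic braids and of $N$-chord diagrams with Enriquez's cyclotomic associators. We prove that, for every $N\ge3$, the mixed pentagon equation alone implies all the other equations of this theory. For $N=2^n\ge4$ we add one explicit "triangle" equation and prove that it cuts out exactly the motivic torsor. This gives all relations among motivic cyclotomic multiple zeta values of level $2^n$. We also show that Enriquez's group is not motivic when $4\mid N$, even with the distribution relations imposed.

## 1. Introduction

### 1.1 Cyclotomic associators

Let $K$ be a field of characteristic $0$ and $\Gamma=\mathbb Z/N$. Let $\mathfrak f$ be the free Lie algebra on $A$ and $B_a$ ($a\in\Gamma$), and put $C=-A-\sum_aB_a$. For a series $f$, write $f(X;Y_a)$ for the result of substituting $A\mapsto X$, $B_a\mapsto Y_a$. Put
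$$\tau_bf=f(A;B_{a+b}),\qquad f^*=f(C;B_{-a}).$$
For $S\subset\Gamma$, the series $f|_S$ is obtained by setting $B_a=0$ for $a\notin S$. We write $c_a$ for the coefficient of $B_a$ in a series, and $\lambda$ for that of $AB_0$.

The Lie algebra $\mathfrak t$ has generators $t_{0i}$ and $t_{ij}^a=t_{ji}^{-a}$, for distinct $i,j\in\{1,2,3\}$ and $a\in\Gamma$. Put $T_{ij}=\sum_at_{ij}^a$. The relations are, for $\{i,j,k\}=\{1,2,3\}$,
$$[t_{0i},t_{jk}^a]=[t_{ij}^a,t_{ik}^{a+b}+t_{jk}^b]=[t_{0i},t_{0j}+T_{ij}]=[t_{0i}+t_{0j}+T_{ij},t_{ij}^a]=0.$$
Put
$$\begin{aligned}
f^{0,i,j}&=f(t_{0i};t_{ij}^a),& f^{0,i,jk}&=f(t_{0i};t_{ij}^a+t_{ik}^a),\\
f^{0i,j,k}&=f(t_{0j}+T_{ij};t_{jk}^a),& f^{0,ij,k}&=f(t_{0i}+t_{0j}+T_{ij};t_{ik}^a+t_{jk}^a).
\end{aligned}$$
For a group-like series $\Psi$, put $\Phi(A,B_0)=\Psi|_{\{0\}}$ and $\Phi^{i,j,k}=\Phi(t_{ij}^0,t_{jk}^0)$. The *mixed pentagon*, *octagon* and *special* equations are
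$$\Psi^{0,1,23}\,\Psi^{01,2,3}=\Phi^{1,2,3}\,\Psi^{0,12,3}\,\Psi^{0,1,2},\tag{P}$$
$$\tau_\gamma\big(\Psi^{-1}e^{\mu B_0/2}\Psi^*\big)\,e^{\mu C/N}\,(\Psi^*)^{-1}e^{\mu B_0/2}\,\Psi\, e^{\mu A/N}=1,\tag{O}$$
$$A+\sum_a\operatorname{Ad}(\tau_a\Psi^{-1})B_a+\operatorname{Ad}(\Psi^{-1}\Psi^*)C=0.\tag{S}$$
In degree one, (P) says that the coefficients of $A$ and $B_0$ vanish.

For $\gamma\in\Gamma^\times$ and $\mu\in K^\times$, the set $\mathrm{Ass}_{\gamma,\mu}(K)$ of *cyclotomic associators* consists of the solutions of (P) and (O) for which $(\mu,\Phi)$ is a Drinfeld associator. The set $\mathrm{GRTM}(K)$ consists of the solutions of (P), (S), and (O) with $(\gamma,\mu)=(1,0)$, for which $\Phi\in\mathrm{GRT}_1(K)$.

These are the conventions of [EF]. In [En, CG], $\Psi$ may carry an extra free factor $e^{\kappa B_0}$, and [CG] writes products in the opposite order.

We use the following results of Enriquez ([En, §7]; see also [EF, §2]).

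**(E1)** GRTM is a pro-unipotent group under $\Psi\circ h=h\cdot\Psi(A;\operatorname{Ad}(\tau_ah^{-1})B_a)$. Each $\mathrm{Ass}_{\gamma,\mu}(K)$ is non-empty, and is a $\mathrm{GRTM}(K)$-torsor under the same formula.

**(E2)** For $\psi\in\mathfrak f$ put $\varphi=\psi|_{\{0\}}$ and $\theta=\psi-\psi^*$. The Lie algebra $\mathfrak{grtm}$ of GRTM is defined by $\varphi\in\mathfrak{grt}_1$ and
$$\psi^{0,1,23}+\psi^{01,2,3}=\varphi^{1,2,3}+\psi^{0,12,3}+\psi^{0,1,2},\tag{p}$$
$$\tau_1\theta=\theta,\qquad \sum_b[\tau_b\psi,B_b]+[\theta,C]=0.$$
Up to sign, its bracket is $\{\psi,\psi'\}=[\psi,\psi']+D_\psi\psi'-D_{\psi'}\psi$. Here $D_\psi$ is the derivation $A\mapsto0$, $B_a\mapsto[B_a,\tau_a\psi]$.

### 1.2 Motives

Let $\zeta=e^{2\pi i/N}$. Let $\Psi_{\rm KZ}$ be the regularized holonomy from $0$ to $1$ of the connection
$$d-A\,d\log z-\sum_aB_a\,d\log(z-\zeta^a).$$
Let $\mathcal U$ be the unipotent motivic Galois group of mixed Tate motives over $\mathbb Z[\zeta,1/N]$, and $\mathcal H$ the graded ring of effective motivic periods, both for the canonical fibre functor. The series $\Psi_{\rm KZ}$ lifts to a series $\Psi^{\mathfrak m}$ over $\mathcal H$. Its coefficients are the motivic cyclotomic multiple zeta values. We use two known results.

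**(M1)** [DG] We have $\mathcal H/((2\pi i)^{\mathfrak m})=\mathcal O(\mathcal U)$, and $\operatorname{Spec}\mathcal H[1/(2\pi i)^{\mathfrak m}]$ is a torsor under $\mathbb G_m\ltimes\mathcal U$. Reducing $\Psi^{\mathfrak m}$ modulo $(2\pi i)^{\mathfrak m}$ gives the map from $\mathcal U$ to group-like series through which $\mathcal U$ acts by $\circ$. If $N=2^n\ge4$, then $\operatorname{Lie}\mathcal U$ is free on $N/4$ generators in each positive degree, so $\dim\mathcal H_d=(N/4+1)^d$.

**(M2)** (Deligne [De2] for $N=4,8$; Hirose [H2] in general.) If $N=2^n\ge4$, then $\mathcal H$ is generated by $(2\pi i)^{\mathfrak m}$ and the coefficients of $\Psi^{\mathfrak m}$.

### 1.3 Previously known results

The main theorem of Calaque and Gonzalez [CG] identifies the equivariant moperad isomorphisms $\widehat{\mathbf{PaB}}{}^\Gamma\to G\mathbf{PaCD}^\Gamma$ that are the identity on objects with cyclotomic associators. It describes them by two series, subject to the duality, hexagon, pentagon, mixed pentagon and octagon equations. Two questions remain.

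*Which equations are needed?* For $N=1$ the pentagon suffices, by Furusho [Fu]. For $N=2$ and $\mu=0$, Enriquez and Furusho [EF] derived the octagon from the mixed pentagon, assuming (S) at the group level. Whether (S) is redundant for general $N$ is left open in [En, Remark 7.8] and [EF], and its redundancy is conjectured in [CG, §5.4].

*Which solutions are motivic?* For $N=2$, GRTM equals $\mathcal U$, by Hirose [H1], building on Hirose and Sato [HS]. For $N=1$ the same equality is the Deligne–Drinfeld conjecture, proved by Brown [Br] and OpenAI [OA]; see also [W, H3]. For $N\ge3$, I know of no earlier complete system of equations for the image of $\mathcal U$. Enriquez and Furusho [EF, §2] ask whether the distribution relations cut it out of GRTM. Hirose [H1, §1] asks whether it is GRTM or a similar subgroup.

### 1.4 New results

The degree-one part of (O) is equivalent to
$$c_{j\gamma}-c_{-j\gamma}=\mu\Big(\frac jN-\frac12\Big)\qquad(0<j<N).\tag{L}$$

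**Theorem 1.** *Let $\Psi$ be a group-like solution of* (P) *over $K$.*

(a) *If $N\ge3$, then* (L) *holds for some $(\gamma,\mu)\in\Gamma^\times\times K$, and it implies $\mu^2=24\lambda$.*

(b) *For any $N$, suppose that* (L) *holds and $\mu^2=24\lambda$. Then $\Psi\in\mathrm{Ass}_{\gamma,\mu}(K)$ if $\mu\neq0$, and $\Psi\in\mathrm{GRTM}(K)$ if $\mu=0$.*

So for $N\ge3$ the moperad isomorphisms of [CG] are described by one series and one equation, and the parameters are read off from the linear term. Part (b) also proves the conjecture of [CG, §5.4].

Now let $N=2M$ be even. Let $\mathfrak q$ be the quotient of $\mathfrak t$ by the $t_{12}^a,t_{23}^a$ with $a$ even and the $t_{13}^a$ with $a$ odd. Put
$$\Delta f=f\big(2t_{01}+t_{02}+T_{12};\ t_{12}^a+t_{23}^a+t_{13}^{2a}\big).$$
The *triangle equation* is
$$\Delta\Psi=e^{c_Mt_{13}^0}\;\Psi^{0,12,3}\,\Psi^{0,1,2}\qquad\text{in }\exp\widehat{\mathfrak q}.\tag{T}$$

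**Theorem 2.** *Let $N=2^n\ge4$ and $\nu=1+4\Gamma$. Let $R$ be the commutative $\mathbb Q$-algebra generated by $\mu$ and the coefficients of a group-like series $\Psi$, subject to* (P), (T), *and* (L) *with $\gamma=-1$. Then $(\mu,\Psi)\mapsto((2\pi i)^{\mathfrak m},\Psi^{\mathfrak m})$ defines an isomorphism $R\cong\mathcal H$. Moreover:*

(a) *$\mathcal U$ is isomorphic to the set of elements of* GRTM *satisfying* (T). *This set is therefore a subgroup, and its Lie algebra is free on $N/4$ generators in each degree.*

(b) *The elements of $\mathrm{Ass}_{\gamma,\mu}(K)$ satisfying* (T) *form a $\mathcal U(K)$-torsor.*

(c) *The map $\Psi\mapsto\Psi|_\nu$ is a bijection from each of these sets onto the set of all group-like series in $A$ and $B_a$ $(a\in\nu)$ whose coefficient of $A$ is zero.*

Let $\mathfrak{grtmd}\subset\mathfrak{grtm}$ be Enriquez's subalgebra defined by the distribution relations.

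**Theorem 3.** *If $4\mid N$, then $\mathfrak{grtmd}$ is strictly larger than the image of $\operatorname{Lie}\mathcal U$.*

This answers the question of [EF] negatively, and shows that the distribution relations cannot replace (T) in Theorem 2. It parallels Zhao's finding [Z] that the double shuffle and distribution relations are incomplete at level $4$.

**Origin of the methods.** The induction in §4 follows Furusho [Fu], and the treatment of (S) extends Drinfeld's [Dr, Prop. 5.7]. The curve behind (T) is the one Hirose and Sato [HS] use at level $2$. The alphabet $\nu$ and the idea of reducing modulo $2$ come from [De2, H2, HS].

## 2. Three facts about 𝔱

**(F1)** [En, §2.1] For each $k$, the elements $t_{0k}$ and $t_{ik}^a$ ($i\ne k$) freely generate an ideal $\mathfrak f_k$. The remaining generators generate a complementary subalgebra, in which $t_{0i}$ and the $t_{ij}^a$ are free. The sum $\Sigma$ of all generators of $\mathfrak t$ is central.

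**(F2)** Write $f\in[\mathfrak f,\mathfrak f]$ as $f\langle C;B_a\rangle$ in the free generators $C,B_a$. Then
$$f^{0,i,j}=f\langle t_{0j};t_{ij}^a\rangle,\quad f^{0i,j,k}=f\langle t_{0k}+T_{ik};t_{jk}^a\rangle,\quad f^{0,ij,k}=f\langle t_{0k};t_{ik}^a+t_{jk}^a\rangle.$$
Indeed, the first argument differs from the image of $C$ by $t_{0i}+t_{0j}+T_{ij}$, by $\Sigma-t_{0i}$, and by $\Sigma$, respectively. In each case this element commutes with the image of $\mathfrak f$. It follows that
$$(f^*)^{0,i,j}=f^{0,j,i},\qquad (f^*)^{0i,j,k}=f^{0i,k,j},\qquad (f^*)^{0,ij,k}=f^{0,k,ij}.$$

**(F3)** Let $\Lambda\subset\Gamma$ be a subgroup and $a,b\in\Gamma$. Define a quotient $\mathfrak t[a,b;\Lambda]$ of $\mathfrak t$ by killing the $t_{12}^e$ with $e\notin a+\Lambda$, the $t_{23}^e$ with $e\notin b+\Lambda$, and the $t_{13}^e$ with $e\notin a+b+\Lambda$.

If two of $t_{12}^e,t_{23}^{e'},t_{13}^{e+e'}$ survive, so does the third. Hence, after a shift of labels, this quotient has the presentation of $\mathfrak t$ for the group $\Lambda$. In particular (F1) holds for its surviving generators. Note that $\mathfrak q=\mathfrak t[1,1;2\Gamma]$.

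## 3. The linearized pentagon

For $f\in\mathfrak f$ put $\partial f=f^{01,2,3}-f^{0,12,3}+f^{0,1,3}$.

**Lemma 4.** *If $f$ is homogeneous of degree $d\ge2$ and $\partial f=0$, then $f=0$.*

*Proof.* Put $v=t_{03}$, $x_a=t_{13}^a$, $y_a=t_{23}^a$ and $X=\sum x_a$. The elements $v,x_a,y_a$ are free by (F1). By (F2),
$$f\langle v;x_a+y_a\rangle=f\langle v+X;y_a\rangle+f\langle v;x_a\rangle.$$
Let $\sum_a\ell_a\operatorname{ad}_C^{d-1}B_a$ be the part of $f\langle C;B_a\rangle$ that is linear in the $B$'s. On the left, the words $v^{d-2}x_ay_a$ and $v^{d-2}y_ax_a$ have equal coefficients. On the right, their coefficients are $\ell_a$ and $-(d-1)\ell_a$. So all $\ell_a$ vanish, and neither side has a term linear in the $y$'s.

Take the part of the left side that is linear in the $y$'s and set $y_a=x_a$. This gives $\sum_r rf_r=0$, where $f_r$ is the part of $f\langle C;B_a\rangle$ of degree $r$ in the $B$'s. Thus $f$ is a Lie polynomial in $C$ alone, and $f=0$. ∎

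**Proposition 5.** *Let $\psi\in\mathfrak f$ be homogeneous of degree $d$ and satisfy* (p). *Assume $c_a=c_{-a}$ if $d=1$, and $\lambda=0$ if $d=2$. Then $\psi\in\mathfrak{grtm}$.*

*Proof.* If $d=1$, then $\psi=\sum_{a\ne0}c_aB_a$. We have $\varphi=\theta=0$, and $\sum_{a,b}c_a[B_{a+b},B_b]=0$ because $c_a=c_{-a}$.

Let $d\ge2$. In $\mathfrak t[0,0;0]$, equation (p) is Drinfeld's pentagon for $\varphi$, since $t_{12}^0$ commutes with $t_{01}+t_{02}$ and with $t_{13}^0+t_{23}^0$. By [Fu], a Lie solution of the pentagon with no terms of degree $\le2$ lies in $\mathfrak{grt}_1$. The antisymmetry, hexagon and special identities of $\mathfrak{grt}_1$ [Dr, §5] then give
$$\varphi^{1,2,3}-\varphi^{1,3,2}+\varphi^{3,1,2}=0,\qquad[\varphi^{1,2,3},t_{23}^0]+[\varphi^{1,2,3}-\varphi^{1,3,2},t_{13}^0]=0.\tag{1}$$

*The octagon.* Let $p(ijk)$ be (p) with $1,2,3$ replaced by $i,j,k$. By (1) and (F2), the combination $p(123)-p(132)+p(312)$ reads
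$$\partial\theta=\psi^{0,1,2}-\psi^{03,1,2}.\tag{2}$$
Let $\tilde\tau_b$ be the automorphism of $\mathfrak t$ that sends $t_{i3}^a$ to $t_{i3}^{a+b}$ for $i=1,2$ and fixes the other generators. It fixes the right side of (2), and $\tilde\tau_b\partial=\partial\tau_b$. Lemma 4 gives $\tau_b\theta=\theta$.

*The special equation.* Put $S=\sum_b[\tau_b\psi,B_b]+[\theta,C]$. By (F2) and the invariance of $\theta$,
$$\partial S=\sum_b\tilde\tau_b\big([U,t_{23}^0]+[V,t_{13}^0]\big)+[\partial\theta,t_{03}],$$
where, by $p(123)$ and $p(132)$,
$$\begin{aligned}
U&=\psi^{01,2,3}-\psi^{0,12,3}=\varphi^{1,2,3}+\psi^{0,1,2}-\psi^{0,1,23},\\
V&=\theta^{01,2,3}-\psi^{0,12,3}+\psi^{0,1,3}=\varphi^{1,2,3}-\varphi^{1,3,2}+\psi^{0,1,2}-\psi^{0,13,2}.
\end{aligned}$$
The relations of $\mathfrak t$ give
$$[\psi^{0,1,23},t_{23}^0]=[\psi^{0,13,2},t_{13}^0]=[\psi^{03,1,2},t_{03}]=0.$$
Using (1) and (2), we obtain $\partial S=[\psi^{0,1,2},\,t_{03}+T_{13}+T_{23}]$. This is zero, because $t_{03}+T_{13}+T_{23}$ commutes with $t_{01}$ and all $t_{12}^a$. By Lemma 4, $S=0$. ∎

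## 4. Proof of Theorem 1

Put $o_a=c_a-c_{-a}$.

**Lemma 6.** *Let $\Psi$ be group-like and satisfy* (P) *in degrees $\le2$. If $a_1,a_2,a_3\in\Gamma$ are non-zero and have sum zero, then*
$$(o_{a_1}+o_{a_2}+o_{a_3})^2=6\lambda.$$

*Proof.* Write
$$\log\Psi=\sum c_aB_a+\sum\lambda_a[A,B_a]+\tfrac12\sum\varepsilon_{a,b}[B_a,B_b]+\cdots,$$
with $\varepsilon$ antisymmetric and $\lambda_0=\lambda$. Consider $\mathfrak t[a,b;0]$ modulo the $t_{0i}$. Its degree-two part is spanned by the non-zero element
$$[t_{12}^a,t_{23}^b]=[t_{23}^b,t_{13}^{a+b}]=[t_{13}^{a+b},t_{12}^a].$$
Its coefficient in the logarithm of (P) gives
$$\lambda_{a+b}-\varepsilon_{a,a+b}+\varepsilon_{a+b,b}+c_ac_b-\tfrac12c_{a+b}(c_a+c_b)=0\qquad\text{for }(a,b)\ne(0,0).$$
Let $a_1+a_2+a_3=0$, with the $a_i$ not all zero. Sum this identity over the six pairs $(a_i,a_{i+1})$ and $(-a_{i+1},-a_i)$, with indices modulo $3$. The $\varepsilon$'s cancel, leaving
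$$\sum_i(\lambda_{a_i}+\lambda_{-a_i})+\sum_{i<j}o_{a_i}o_{a_j}=0.$$
The triple $(a,-a,0)$ gives
$$\lambda_a+\lambda_{-a}=\tfrac12o_a^2-\lambda\qquad(a\ne0).\tag{3}$$
Substituting (3) into the previous identity proves the lemma. ∎

Suppose $N\ge3$ and $\psi$ is a degree-two solution of (p). Lemma 6 for $e^\psi$ and the triple $(1,1,-2)$ gives $\lambda=0$. So Proposition 5 has the following consequence.

**Corollary 7.** *If $N\ge3$, every homogeneous solution of* (p) *of degree $\ge2$ lies in $\mathfrak{grtm}$.*

*Proof of Theorem 1(a).* Put $\mu=2(2o_1-o_2)$. By Lemma 6, $\mu^2=24\lambda$, and $o_a+o_b-o_{a+b}=\pm\mu/2$ whenever $a,b,a+b$ are non-zero.

If $\mu=0$, then $o:\Gamma\to K$ is additive, hence zero, and (L) holds.

If $\mu\ne0$, put $r(0)=0$ and $r(a)=o_a/\mu+\frac12$ for $a\ne0$. Then $r(a)+r(b)-r(a+b)\in\{0,1\}$ for all $a,b$. The value is $0$ when $b=0$, and $1$ when $b=-a\neq0$. Summing over $b$ shows that $Nr(a)\in\{1,\dots,N-1\}$ for $a\ne0$. Hence $a\mapsto Nr(a)\bmod N$ is an injective endomorphism of $\Gamma$. Let $\gamma$ be the preimage of $1$. Then $r(j\gamma)=j/N$ for $0<j<N$, which is (L).

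Finally, for any $(\gamma,\mu)$ satisfying (L), Lemma 6 for $(\gamma,\gamma,-2\gamma)$ gives $\mu^2=24\lambda$. ∎

*Proof of Theorem 1(b).* Let $Y=\mathrm{Ass}_{\gamma,\mu}(K)$ if $\mu\neq0$, and $Y=\mathrm{GRTM}(K)$ if $\mu=0$. It is non-empty by (E1). Its elements satisfy (L), and they satisfy $24\lambda=\mu^2$ by the hexagon in degree two.

Suppose $\Psi'\in Y$ agrees with $\Psi$ in degrees $<d$. The degree-$d$ part $\psi$ of $\Psi-\Psi'$ is a Lie element satisfying (p) and the other hypotheses of Proposition 5. So $\psi\in\mathfrak{grtm}$. Its exponential in GRTM has the form $h=1+\psi+(\text{higher terms})$. Then $\Psi'\circ h\in Y$ agrees with $\Psi$ in degrees $\le d$.

By induction, $\Psi$ satisfies the equations of $Y$ in every degree. ∎

## 5. The triangle equation is motivic

**Proposition 8.** *For even $N$, the series $\Psi^{\mathfrak m}$ satisfies* (P), (T), *and* (L) *with $(\gamma,\mu)=(-1,(2\pi i)^{\mathfrak m})$.*

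*Proof.* For $\Psi_{\rm KZ}$ we have $c_a=\log(1-\zeta^{-a})$ when $a\ne0$. This gives (L) and $c_M=\log2$. Both identities lift to $\mathcal H$, because the period map is injective in weight one.

*The triangle for $\Psi_{\rm KZ}$.* Let $W\subset\mathbb G_m^2$ be the complement of the curves $x=\zeta^a$ and $y=\zeta^a$ ($a$ odd) and $xy=\zeta^a$ ($a$ even). In the coordinates $(z_1:z_2:z_3)=(xy:y:1)$, it is the complement of a line arrangement. It carries the flat $\mathfrak q$-valued connection
$$d-\sum_it_{0i}\,d\log z_i-\sum_{i<j}\sum_at_{ij}^a\,d\log(z_i-\zeta^az_j).$$
The real triangle $0<y\le x\le1$, minus the point $(1,1)$, lies in $W$. Regularize at its three vertices using the local equations $x,y$ at $(0,0)$, $y$ at $(1,0)$, and $1-xy$ at $(1,1)$.

Reading off residues, the holonomy along $y=0$ is $\Psi_{\rm KZ}^{0,1,2}$, and the holonomy along $x=1$ is $\Psi_{\rm KZ}^{0,12,3}$. On the diagonal $x=y=z$, the residues at $0$ and $\zeta^a$ are $\Delta A$ and $\Delta B_a$. So the holonomy along the diagonal, regularized by $1-z$ at its endpoint, is $\Delta\Psi_{\rm KZ}$. At that endpoint $1-xy\sim2(1-z)$, and the residue is $t_{13}^0$. Flatness gives
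$$\Delta\Psi_{\rm KZ}=2^{t_{13}^0}\,\Psi_{\rm KZ}^{0,12,3}\,\Psi_{\rm KZ}^{0,1,2}.$$

*The motivic lift.* This identity expresses an equality of paths in the fundamental groupoid of $W$. The base points are tangential base points of two rational curves in $W$, namely the diagonal and the line $x=1$, and they are defined over $\mathbb Q(\zeta)$. The corresponding unipotent path torsors are therefore mixed Tate over $\mathbb Q(\zeta)$ [DG, §§3–4].

Four maps into these torsors occur. Three come from $\mathbb G_m\setminus\mu_N$, one for each side. The fourth comes from the punctured tangent line of the diagonal at $(1,1)$, and produces the factor $2^{t_{13}^0}$. They are morphisms of mixed Hodge structures for every complex embedding [De1, §15]. They are therefore motivic, because the Hodge realization is fully faithful [DG, Prop. 2.14]. On the canonical fibre functor they are the substitutions written above. Hence the same equality of paths gives (T) for $\Psi^{\mathfrak m}$.

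Equation (P) is known to be motivic (see [EF, §2], [H1, §1]). It follows in the same way from the pentagon of paths that proves it for $\Psi_{\rm KZ}$ in [En, §2.2]. ∎

The linearization of (T) at $\Psi=1$ is
$$\Delta\psi=c_Mt_{13}^0+\psi^{0,12,3}+\psi^{0,1,2}\qquad\text{in }\mathfrak q.\tag{t}$$
By Proposition 8 and (M1), the image of $\operatorname{Lie}\mathcal U$ satisfies (t).

Suppose $\psi$ has degree $\ge2$ and satisfies (p) and (t). In $\mathfrak q$ we have $t_{12}^0=0$, so $\varphi^{2,1,3}=0$. Combining (t) with $p(213)$ gives
$$\psi^{0,2,13}=\Delta\psi-\psi^{02,1,3}-\theta^{0,1,2}\qquad\text{in }\mathfrak q.\tag{4}$$

## 6. Rigidity at level 2ⁿ

**Proposition 9.** *Let $N=2^n\ge4$. Let $\psi$ be a homogeneous Lie polynomial over $\mathbb Q$ of degree $d\ge2$ satisfying* (p) *and* (t). *If $\psi|_\nu=0$, then $\psi=0$.*

*Proof.* Put $g=\psi|_{1+2\Gamma}$. In substitutions into $g$, the index $a$ runs over the odd residues.

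**Step 1. It suffices to prove $g=0$.** Reducing (t) modulo the ideal $\mathfrak f_2$ of $\mathfrak q$, and using (F1), gives the distribution relation
$$\psi|_{2\Gamma}=\psi(2A;B_{2a}).\tag{5}$$
Suppose $g=0$. In $\mathfrak t[0,1;2\Gamma]$ the terms $\psi^{01,2,3}$, $\psi^{0,12,3}$ and $\varphi^{1,2,3}$ then vanish, so (p) becomes $\psi^{0,1,23}=\psi^{0,1,2}$. In this quotient, $t_{01}$, the $t_{12}^a$ with $a$ even, and the $t_{13}^a$ with $a$ odd are free. Hence $\psi=\psi|_{2\Gamma}$.

Iterating (5) $n$ times gives $\psi=\psi(NA;B_0)$. So $\psi$ involves only $A$ and $B_0$, and it is unchanged when $A$ is multiplied by $N$. It is therefore a Lie polynomial in $B_0$ alone, and $\psi=0$.

**Step 2. An equation for $g$ modulo 2.** Work in the quotient $\mathfrak t[1,1;4\Gamma]$ of $\mathfrak q$. Put
$$v=t_{02},\qquad z_b=\begin{cases}t_{23}^b&b\equiv1\pmod4,\\ t_{12}^{-b}&b\equiv3\pmod4,\end{cases}\qquad w_e=t_{13}^e\quad(e\equiv2\bmod 4).$$
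The elements $v,z_b$ freely generate $\mathfrak f_2$. Put $X=T_{12}=\sum_{b\equiv3}z_b$. Put $s_a=z_a+z_{-a}$ for $a\in\nu$, and $s_a=0$ otherwise.

Let $E=2+4\Gamma$. By (5), $\psi|_E=g(2A;B_{2a})$. Since $E=-E$, it follows that
$$\theta|_E=g(2A;B_{2a})-g(2C|_E;B_{-2a}).$$
By Corollary 7, $\theta$ is invariant under all $\tau_b$, so $\theta|_\nu=\tau_{-1}(\theta|_E)$. Every term of (4) is now expressed through $g$:
$$\begin{aligned}g(v;z_a)={}&g(2t_{01}+v+X;\,s_a+w_{2a})-g(2t_{01}+2X;\,w_{2a})\\&-g(2t_{01};\,z_{1-2a})+g(-2t_{01}-2X;\,z_{1+2a}).\end{aligned}\tag{6}$$

For odd $b$, let $|b|$ be whichever of $\pm b$ lies in $\nu$. The relations of $\mathfrak t$ give
$$[w_e,v]=0,\qquad[w_e,z_b]=[z_b,z_{b'}],\tag{7}$$
where $b'$ is the odd residue with $b'\not\equiv b\pmod4$ and $|b|+|b'|=e$. They also give $[t_{01},v]=[v,X]$. Finally, $[t_{01},z_b]$ is $0$ for $b\equiv1$, and $[z_b,v+X]$ for $b\equiv3$.

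These derivations have integer coefficients. They define a semidirect product of free Lie rings
$$\mathfrak L=\operatorname{Lie}_{\mathbb Z}(v,z_b)\rtimes\operatorname{Lie}_{\mathbb Z}(t_{01},w_e).$$
Let $\operatorname{pr}$ be its linear projection onto the first factor.

Suppose $g\ne0$. Scale it to lie in the free Lie ring and be non-zero modulo $2$. By (F1), the projection of (6) is an identity in $\operatorname{Lie}_{\mathbb Z}(v,z_b)$. Reducing modulo $2$ gives
$$g(v;z_a)=\operatorname{pr}g(v+X;\,s_a+w_{2a})+g(0;z_{1-2a})+g(0;z_{1+2a}).\tag{8}$$
We view (8) in $\mathbb F_2\langle v,z_b\rangle$, where its left side is non-zero. We will construct a filtration in which the right side is strictly lower than the left.

**Step 3. Heights.** Write an odd residue as $b=1+2m$ with $m\in\mathbb Z/M$. Regard the binary digits $m_0,\dots,m_{n-2}$ of $m$ as $\mathbb F_2$-valued functions of $b$. For $j=\sum j_i2^i<M$, put
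$$p_j=\prod_im_i^{j_i}=\binom mj\bmod2.$$
The second equality is Lucas's theorem. The $p_j$ form a basis of the functions on odd residues.

Give $p_j$ *height* $j$, and give $p_j(b)p_{j'}(b')$ height $j+j'$. The height of a function of one or two odd residues is the largest height occurring in its expansion, with $\operatorname{ht}0=-\infty$. Since $m_i^2=m_i$, we have $\operatorname{ht}(pq)\le\operatorname{ht}p+\operatorname{ht}q$.

Put $z(p)=\sum_bp(b)z_b$ and $B(p)=\sum_bp(b)B_b$. The algebra $\mathbb F_2\langle v,z_b\rangle$ is free on $v$ and the $z(p_j)$. Give these generators heights $1$ and $j$. Add heights along words, and take the maximum over the words of a polynomial. Then $\sum F(b,b')z_bz_{b'}$ has the same height as the function $F$, and $X=z(p_1)$ has height $1$.

Let $h=\operatorname{ht}g(v;z_a)$. Modulo $2$, $g$ is a sum of Lie monomials in $A$ and the $B(p_j)$, each of height $\le h$ when $A$ has height $1$ and $B(p_j)$ has height $j$.

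Write $|b|=1+4u$ with $u\in\mathbb Z/(M/2)$. The map $b\mapsto-b$ complements all digits of $m$, so the digits of $u$ are $u_i=m_{i+1}+m_0$. Therefore, as functions of $b$,
$$\operatorname{ht}\binom uk\le2k\quad(k<M/2),\qquad\operatorname{ht}p_j(|b|)\le j.\tag{9}$$

For a function $p$ of $m\in\mathbb Z/M$, let $\bar p(u)$ be the sum of its values at the two lifts of $u\in\mathbb Z/(M/2)$. Then $\bar p_j=0$ for $j<M/2$. For $j\ge M/2$ and $k=j-M/2$,
$$\bar p_j(u)=\binom uk,\qquad 2k+1\le j,\quad\text{with equality only if }j=M-1.\tag{10}$$

**Step 4. The sum of the last two terms of (8) has height $<h$.** For $a=1+2m$ we have
$$1-2a=-(1+4m),\qquad 1+2a=-\big(1+4(-1-m)\big).$$
So the two substitutions send $B(p_j)$ to $z\big(m_0\,\bar p_j(u)\big)$ and $z\big(m_0\,\bar p_j(-1-u)\big)$, and both kill $A$. By (9) and (10), both images have height $\le j$. The map $u\mapsto-1-u$ complements digits, so the two images differ by an element of height $<j$. Hence the two values of any monomial of height $\le h$ differ by an element of height $<h$.

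**Step 5. The first term on the right of (8) has height $<h$.** This substitution sends $A$ to $v+X$, which has height $1$. It sends $B(p)$ to $z(\tilde p)+w(p)$, where
$$\tilde p(b)=p(|b|),\qquad w(p)=\sum_u\bar p(u)\,w_{2+4u}.$$
By (9), $z(\tilde p_j)$ has height $\le j$.

We claim that the derivation $\operatorname{ad}w(p_j)$ raises heights by strictly less than $j$. It kills $v$. By (7),
$$[w(p_j),z(q)]=\sum_{b,b'}F_j(b,b')\big(q(b)+q(b')\big)z_bz_{b'},\qquad F_j=(m_0+m_0')\,\bar p_j(u+u'),$$
where primes refer to $b'$. If $j<M/2$, then $F_j=0$. Otherwise Vandermonde's identity and (9) give $\operatorname{ht}F_j\le2k+1$. By (10), this proves the claim unless $j=M-1$.

For $j=M-1$, the function $\bar p_j$ is the indicator of $-1$. So $F_j$ is supported where $m_0'\ne m_0$ and $u'=-1-u$. These conditions say that $m'$ and $m$ differ exactly in the digit $m_0$. On this set $q(b)+q(b')=(\partial q/\partial m_0)(b)$, whose height is less than that of $q$. The claim follows.

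Now expand $\operatorname{pr}g(v+X;s_a+w_{2a})$ multilinearly. There are three kinds of terms.

- The terms containing no $w(p_j)$ sum to $g(v+X;s_a)$. This is zero because $g|_\nu=0$.
- The terms containing only $w(p_j)$'s are killed by $\operatorname{pr}$.
- Every other term contains some $w(p_j)$ and some letter from $\mathfrak f_2$. By the Jacobi identity, it is a sum of expressions $\operatorname{ad}(\xi_1)\cdots\operatorname{ad}(\xi_{d-1})\xi_d$ in the same letters, with $\xi_d$ from $\mathfrak f_2$. By the claim, each has height $<h$.

By Steps 4 and 5, the right side of (8) has height $<h$, while the left side has height $h$. This contradiction shows that $g=0$. ∎

## 7. Proof of Theorem 2

Grade $R$ by giving $\mu$ degree $1$ and the coefficient of a word its length. The defining equations are homogeneous. Let $Q$ be the polynomial ring in $\mu$ over the coordinate ring of group-like series in $A$ and $B_a$ ($a\in\nu$) with zero coefficient of $A$.

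The shuffle algebra on these $N/4+1$ letters is a polynomial algebra, and the coefficient of $A$ is one of its generators. So $\dim Q_d=(N/4+1)^d$. Restriction to $\nu$ and Proposition 8 give graded homomorphisms
$$Q\longrightarrow R\longrightarrow\mathcal H.$$

We show that the first is surjective. By the graded Nakayama lemma, it suffices to show that it is injective on tangent spaces at $(\mu,\Psi)=(0,1)$. So let $\psi$ be a homogeneous Lie solution of the linearized equations, with $\mu=0$ and $\psi|_\nu=0$.

In degree $\ge2$, Proposition 9 gives $\psi=0$. In degree $1$, equation (p) kills the coefficients of $A$ and $B_0$. Equation (L) gives $c_a=c_{-a}$, so $c_a=0$ for all odd $a$. The coefficient of $t_{13}^{2a}$ in (t) gives $c_{2a}=c_a+c_{a+M}$ for $2a\ne0$. Induction on the $2$-adic valuation then gives $\psi=0$.

The second map is surjective by (M2), and $\dim Q_d=\dim\mathcal H_d$ by (M1). Hence both maps are isomorphisms.

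It remains to deduce (a)–(c). By Theorem 1, the sets in (a) and (b) are exactly the solution sets of (P), (T) and (L) for the given parameters. Condition (L) is unchanged by $(\gamma,\mu)\mapsto(-\gamma,-\mu)$. Multiplying all labels by a unit congruent to $1$ modulo $4$ preserves (P), (T), $\circ$ and $\nu$. So we may assume $\gamma=-1$.

The sets in question are then the fibres of $\mu$ on $\operatorname{Spec}R$. Parts (a) and (b) follow from $R\cong\mathcal H$ and (M1). Part (c), which also shows that the fibres have $K$-points, follows from $Q\cong R$. ∎

## 8. Proof of Theorem 3

All the spaces involved are defined over $\mathbb Q$, so we may work over $\mathbb C$. The group $\Gamma^\times$ acts on $\mathfrak{grtm}$ by multiplying labels, compatibly with the bracket. By Proposition 5, $\eta=B_M$ lies in $\mathfrak{grtm}$. It is fixed by $\Gamma^\times$.

We choose a primitive Dirichlet character $\chi$ modulo $N$ and an element $\sigma\in\mathfrak{grtm}$, as follows.

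- If $N>4$, take $\chi$ even and $\sigma=\sum_a\chi(a)B_a$, which lies in $\mathfrak{grtm}$ by Proposition 5. Such a $\chi$ exists: every prime power greater than $4$ has primitive characters of both parities, and the primitive character modulo $12$ is even.
- If $N=4$, take $\chi$ odd. By Theorem 2, there is a degree-two element of $\mathfrak{grtm}$ that restricts to $[A,B_1]$ on $\nu$. By (3), its coefficient of $[A,B_3]$ is $-1$. Let $\sigma$ be its odd part under $-1\in\Gamma^\times$.

In both cases $\sigma$ is an eigenvector for $\Gamma^\times$ with character $\bar\chi$. Its part linear in the $B$'s is $\sum_a\chi(a)\operatorname{ad}_A^rB_a$, with $r=0$ or $r=1$. Put $\psi=\{\eta,\sigma\}\in\mathfrak{grtm}$. It is also a $\bar\chi$-eigenvector.

*The element $\psi$ lies in $\mathfrak{grtmd}$.* For a factorization $N=eN'$ with $e>1$, the distribution relation [EF, §2] compares the images of $\psi$ under two maps to level $N'$. The first is $A\mapsto eA$, $B_a\mapsto B_{a\bmod N'}$. The second fixes $A$, sends $B_{ea}$ to $B_a$, and kills the other letters. Both maps are invariant under units congruent to $1$ modulo $N'$. Since $\chi$ is primitive, both kill $\psi$.

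*The element $\psi$ violates* (t). Suppose it satisfies (t), and consider (4) in the quotient $\mathfrak t[1,M-1;0]$ of $\mathfrak q$. By the formula for the bracket, $\psi$ lies in the ideal generated by $B_M$ and the elements $[B_a,B_{a+M}]$. Each term on the right of (4) vanishes:

- We have $\psi|_{\{1\}}=\psi|_{\{-1\}}=0$, so $\theta^{0,1,2}=\psi^{0,1,2}-\psi^{0,2,1}=0$.
- The second map above, for $e=2$, gives $\psi|_{2\Gamma}=0$. So $\psi^{02,1,3}=0$.
- We have $\Delta B_M=t_{13}^0=0$. Put $y_a=t_{12}^a+t_{23}^a$, which commutes with $t_{13}^{2a}$. Then $[\Delta B_a,\Delta B_{a+M}]=[y_a,y_{a+M}]$. This is zero, because $y_a\neq0$ only for $a\in\{1,M-1\}$. So $\Delta\psi=0$.

Hence $\psi^{0,2,13}=0$. By (F1), this means $\psi|_{\{-1,M-1\}}=0$.

On the other hand, $\psi\equiv D_\eta\sigma$ modulo the ideal generated by $B_M$, and $\chi(1+M)=-1$ by primitivity. So the part of $\psi|_{\{-1,M-1\}}$ that is quadratic in the $B$'s is
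$$2\chi(-1)\operatorname{ad}_A^r[B_{-1},B_{M-1}]\ne0.$$
This is a contradiction.

The image of $\operatorname{Lie}\mathcal U$ lies in $\mathfrak{grtmd}$ [EF, §2] and satisfies (t). It therefore does not contain $\psi$, and the inclusion is strict. ∎

## References

- [Br] F. Brown, *Mixed Tate motives over Z*, Ann. of Math. 175 (2012).
- [CG] D. Calaque, M. Gonzalez, *A moperadic approach to cyclotomic associators*, arXiv preprint (2020).
- [De1] P. Deligne, *Le groupe fondamental de la droite projective moins trois points*, in Galois groups over Q, MSRI Publ. 16 (1989).
- [De2] P. Deligne, *Le groupe fondamental unipotent motivique de $\mathbb G_m-\mu_N$, pour $N=2,3,4,6$ ou $8$*, Publ. Math. IHÉS 112 (2010).
- [DG] P. Deligne, A. Goncharov, *Groupes fondamentaux motiviques de Tate mixte*, Ann. Sci. ENS 38 (2005).
- [Dr] V. Drinfeld, *On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$*, Leningrad Math. J. 2 (1991).
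- [En] B. Enriquez, *Quasi-reflection algebras and cyclotomic associators*, Selecta Math. 13 (2008).
- [EF] B. Enriquez, H. Furusho, *Mixed pentagon, octagon and Broadhurst duality equations*, J. Pure Appl. Algebra 216 (2012).
- [Fu] H. Furusho, *Pentagon and hexagon equations*, Ann. of Math. 171 (2010).
- [H1] M. Hirose, *The cyclotomic Grothendieck–Teichmüller group and the motivic Galois group*, arXiv:2301.04064.
- [H2] M. Hirose, *Mixed Tate motives and cyclotomic multiple zeta values of level $2^n$ or $3^n$*, arXiv:2408.15975.
- [H3] M. Hirose, *Confluence relations, Hoffman basis over $\mathbb Z_{(2)}$, and the Deligne–Drinfeld conjecture*, arXiv:2610.23719.
- [HS] M. Hirose, N. Sato, *The motivic Galois group of mixed Tate motives over $\mathbb Z[1/2]$ and its action on the fundamental group of $\mathbb P^1\setminus\{0,\pm1,\infty\}$*, arXiv:2007.04288.
- [OA] OpenAI, *The Deligne–Drinfeld conjecture*, preprint (2026), github.com/openai/math.
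- [W] T. Willwacher, *The Deligne–Drinfeld conjecture after OpenAI*, arXiv:2610.15592.
- [Z] J. Zhao, *Standard relations of multiple polylogarithm values at roots of unity*, arXiv:0707.1459.
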